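\documentclass[12pt]{article}
\title{Multiplicative chaos and multifractality\\ in the decaying Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\M}{\mathsf M}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\bu}{\mathbf u}
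\newcommand{\bw}{\mathbf w}
\newcommand{\by}{\mathbf y}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dsum}{\sideset{}{^*}\sum}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}
\maketitle

\begin{abstract}
We determine the fine structure of the spectral measure of the one-dimensional Anderson model with a potential of size $k^{-1/2}$. Magnified around a nonzero energy in the singular continuous region, or at the mobility edge, the measure converges in law to Gaussian multiplicative chaos. We also find its almost sure multifractal spectrum on both sides of the mobility edge, and the decay exponent of the return probability.
\end{abstract}

\section{Introduction}

Fix $\lambda>0$ and let $\omega_1,\omega_2,\dots$ be independent, uniformly bounded random variables with mean $0$ and variance $1$. The critically decaying Anderson model is the operator
\[
(Hf)_k=f_{k+1}+f_{k-1}+V_kf_k,\qquad V_k=\frac{\lambda\omega_k}{\sqrt k},\qquad f_0=0,
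\]
on $\ell^2(\{1,2,\dots\})$. Let $\mu$ be its spectral measure at the cyclic vector $\delta_1$, and set
\[
\mu_\eps(x)=\mu([x-\eps,x+\eps]),\qquad \gamma(x)=\frac{\lambda}{\sqrt{4-x^2}},\quad |x|<2.
\]
For i.i.d.\ $\omega_k$ with a density, \cite{KLS} proved that $\mu$ is singular continuous of dimension $1-\gamma^2$ where $\gamma<1$, and pure point where $\gamma>1$.

This describes $\mu$ at its typical points. It leaves open what the law of $\mu$ is on small scales, and what its multifractal spectrum is. \cite{Vir} asked about the fractal spectrum of an exactly solvable unitary analogue of $\mu$, built from the circular beta ensemble. \cite{CN} answered by showing that this analogue is a Gaussian multiplicative chaos. We answer both questions for the Schr\"odinger operator, the first one for $\gamma\le1$.

Let $\mathsf h$ be the centered Gaussian field on $\R$, defined modulo constants, with covariance $-2\log|x-y|$. Fix the constant by $\int_{-1}^1\mathsf h=0$, and let $\mathsf h_\eps$ be a mollification at scale $\eps$. The chaos measures are the limits in probability
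\[
\M_\gamma=\lim_{\eps\to0}\eps^{\gamma^2}e^{\gamma\mathsf h_\eps(x)}dx\quad(\gamma<1),\qquad \M_1=\lim_{\gamma\uparrow1}\frac{\M_\gamma}{1-\gamma}.
\]
They have no atoms and charge every interval, see \cite{Ber}, \cite{APS} and \cite{Pow}.

\begin{theorem}\label{thm:chaos}
Let $0<|E|<2$ and assume that $\gamma=\gamma(E)\le1$. As $\eps\to0$,
\[
\frac{\mu(E+\eps\,\cdot\,)}{\mu_\eps(E)}\ \longrightarrow\ \frac{\M_\gamma}{\M_\gamma([-1,1])}
\]
in law, with respect to the vague topology.
\end{theorem}

The second result concerns all energies at once. For $\alpha>0$ define
\[
\cE_\alpha=\Big\{x:\ \lim_{\eps\to0}\frac{\log\mu_\eps(x)}{\log\eps}=\alpha\Big\},\qquad
f_x(\alpha)=1-\frac{(\alpha-1-\gamma(x)^2)^2}{4\gamma(x)^2}.
\]
We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$.

\begin{theorem}\label{thm:dim}
Almost surely, for every $\alpha>0$ and every nonempty open $\cU\subset(-2,2)$,
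\[
\dim(\cE_\alpha\cap\cU)=\sup_{x\in\cU}\max(f_x(\alpha),0).
\]
\end{theorem}

Thus the local multifractal spectrum is an exact parabola, given by the same formula on both sides of the mobility edge. The dimension found by \cite{KLS} is the single point $\alpha=1-\gamma^2$ at which $f_x(\alpha)=\alpha$.

We also compute the scaling exponents of the moment sums
\[
Z_q(I,\eps)=\sum_{x\in I\cap\eps\ZZ}\mu_\eps(x)^q .
\]
These do detect the transition. With $q_\gamma=\min(\gamma^{-1},\gamma^{-2})$ put
\[
\tau(\gamma,q)=\begin{cases}
(1+\gamma)^2q,&q\le-1/\gamma,\\
(q-1)(1-\gamma^2q),&-1/\gamma\le q\le q_\gamma,\\
(1-\gamma)_+^2\,q,&q\ge q_\gamma.
\end{cases}
\]

\begin{theorem}\label{thm:Lq}
Almost surely, for every $q\in\R$ and every compact interval $I\subset(-2,2)\setminus\{0\}$ of positive length,
\[
\lim_{\eps\to0}\frac{\log Z_q(I,\eps)}{\log\eps}=\min_{x\in I}\tau(\gamma(x),q).
\]
\end{theorem}

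The case $q=2$ gives the decay of the averaged return probability.

\begin{corollary}\label{cor:return}
For $I$ as above let $\varphi=\ind_I(H)\delta_1$ and $\bar\gamma=\max_I\gamma$. Almost surely, as $t\to\infty$,
\[
\frac1t\int_0^t|\langle\varphi,e^{-isH}\varphi\rangle|^2ds=t^{-D+o(1)},\qquad
D=\begin{cases}1-2\bar\gamma^2,&\bar\gamma\le1/2,\\ 2(1-\bar\gamma)_+^2,&\bar\gamma\ge1/2.\end{cases}
\]
\end{corollary}

No regularity of the $\omega_k$ is needed, so Bernoulli potentials are included. As far as we know, these results are new for every choice of the $\omega_k$. For $\gamma>1$ we prove that a local limit exists and depends only on $\gamma$ (Proposition \ref{prop:univ}), but we do not identify it.

\subsection*{Structure of the paper}

The method comes from \cite{VV20}, who compared the circular beta ensemble with its scaling limit. They encode the operator by a random walk in the hyperbolic plane and couple this walk to hyperbolic Brownian motion. The linear rate of escape lets them cut off the singular end of the path, and closeness of the remaining paths gives closeness of the operators.

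We apply this scheme to two walks, one for $H$ and one for the measure of Chhaibi and Najnudel. They are introduced in Section \ref{s:op}. In Section \ref{s:coupling} both are coupled to the same Brownian path. The steps of the Schr\"odinger walk are not isotropic, so an invariance principle takes the place of the embedding by stopping times. Section \ref{s:pert} bounds the effect of a change of energy in terms of the path, and uses the rate of escape to control the singular end. Theorem \ref{thm:chaos} is proved in Section \ref{s:proof}.

The bounds in terms of the path are deterministic, so they also apply at the exceptional energies where the walk escapes at an atypical speed. In Section \ref{s:dim} we show that this speed determines the local dimension of $\mu$, and prove Theorem \ref{thm:dim}. Section \ref{s:Lq} treats the moment sums. Two estimates on Pr\"ufer variables are proved in the Appendix.

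\subsection*{Historical background}

The transition from point to continuous spectrum at the decay rate $k^{-1/2}$ was found by \cite{DSS} and, in the continuum, by \cite{KU}. The dimension formula of \cite{KLS} rests on the power-law subordinacy theory of \cite{JL}. \cite{GKT} derived lower bounds on the spectral measure of small intervals from transfer matrix norms, and used them to bound transport in this model. Multifractal spectra, and parabolic ones in particular, are a central prediction of the physics literature on Anderson transitions, see \cite{EM}.

The eigenvalues of such operators in a large box are described locally by the $\mathrm{Sine}_\beta$ process with $\beta=2/\gamma^2$. See \cite{KVV}, where the diffusion limit of the transfer matrices also appears, as well as \cite{KoN} and \cite{Nak}. These results concern the positions of eigenvalues, and not the spectral weights of the infinite operator.

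The solvable unitary model has the Verblunsky coefficients of \cite{KN} in reverse order. Its dimension was studied by \cite{AN}. The identity of \cite{CN} is the result closest to ours, and it is an input to Theorem \ref{thm:chaos}. It requires rotationally invariant coefficients with specific beta distributions. The logarithmic correlations of Pr\"ufer amplitudes, which we use in Section \ref{s:dim}, underlie the work of \cite{CMN} and \cite{AZ} on maxima of characteristic polynomials.

\section{Walks and operators}\label{s:op}

For any sequence $A_1,A_2,\dots\in\SL$ and $k\le l$ we write
\[
T_{l,k}=A_l\cdots A_{k+1},\qquad T_{k,l}=T_{l,k}^{-1},\qquad r_k=|T_{k,0}e_1|.
\]
Let $O_k$ be the rotation with $O_kT_{k,0}e_1=r_ke_1$. Matrices act on the upper half plane $\HH$ by M\"obius maps, and the walk of the sequence is $b_k=T_{k,0}^{-1}i$. It satisfies $\Im b_k=r_k^{-2}$ and $d_\HH(b_k,b_l)=2\log\|T_{l,k}\|$. We often use that $\|T^{-1}\|=\|T\|$ when $\det T=1$. Set
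\[
J=\mat0{-1}10,\qquad\Sigma_1=\mat100{-1},\qquad\Sigma_2=\mat0110 .
\]

\subsection{Transfer matrices and quadrature}

Let $u_k(x)$ solve $u_{k+1}+u_{k-1}+V_ku_k=xu_k$ with $u_0=0$, $u_1=1$. The polynomials $u_1,u_2,\dots$ are orthonormal in $L^2(\mu)$, and $\bu_k=(u_{k+1},u_k)^\top$ satisfies
\begin{equation}\label{transfer}
\bu_k(x)=\mat{x-V_k}{-1}10\bu_{k-1}(x),\qquad\bu_0=e_1.
\end{equation}

We recall some classical facts, see \cite{Akh}. Put $K_n=\sum_{k=1}^nu_k^2$. For $t\in\R$ the zero set $\cN_{n,t}$ of $u_{n+1}-tu_n$ consists of $n$ real points $y_1<\dots<y_n$, which interlace the zeros of $u_n$. The measure $\sum_j\delta_{y_j}/K_n(y_j)$ has the same moments as $\mu$ up to order $2n-2$. The Chebyshev--Markov--Stieltjes inequalities state that
\begin{equation}\label{CMS}
\sum_{i<j}\frac1{K_n(y_i)}\le\mu((-\infty,y_j))\le\mu((-\infty,y_j])\le\sum_{i\le j}\frac1{K_n(y_i)}.
\end{equation}
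Since $(u_{n+1}/u_n)'=K_n/u_n^2$, a change of variables gives, for $w\in\HH$ and measurable $g\ge0$,
\begin{equation}\label{average}
\int_\R\sum_{y\in\cN_{n,t}}g(y)\,\frac{\Im w\,dt}{\pi|t-w|^2}=\frac{\Im w}\pi\int_\R\frac{g(x)K_n(x)}{|u_{n+1}(x)-wu_n(x)|^2}\,dx.
\end{equation}
For each $t$ the discrete measures above converge weakly to $\mu$. Averaging over $t$ gives the formula of \cite{Car}:
\begin{equation}\label{carmona}
\frac{\Im w}{\pi}\,\frac{dx}{|u_{n+1}(x)-wu_n(x)|^2}\longrightarrow\mu\qquad\text{weakly}.
\end{equation}

\subsection{Two chains}

We use two recursions of the form
\begin{equation}\label{chain}
\bw_k(z)=W_k(z)\bw_{k-1}(z),\qquad W_k(z)=A_ke^{-zJD_k},\qquad\bw_0=e_1.
\end{equation}
The $A_k\in\SL$ are independent. The $D_k$ are deterministic and positive semidefinite, and their Ces\`aro means tend to $\frac12\Id$. In both cases $\|e^{-zJD_k}-\Id\|\le|z|$ for $|z|\le1$.

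\medskip\noindent\textbf{The Schr\"odinger chain.} Let $E=2\cos\kappa\neq0$ with $0<\kappa<\pi$, and let $\gamma=\gamma(E)$. Define
\[
\bw_k(z)=e^{-k\kappa J}\big(u_{k+1}-u_k\cos\kappa,\ u_k\sin\kappa\big)^\top,
\]
with the polynomials evaluated at $E+z\sin\kappa$. Let $D_k$ be the orthogonal projection onto $e^{-k\kappa J}e_2$, so that $(JD_k)^2=0$. Then \eqref{transfer} becomes \eqref{chain} with
\begin{equation}\label{Aschr}
A_k=\Id+\frac{V_k}{\sin\kappa}JD_k=\Id+\frac{\gamma\omega_k}{\sqrt k}\big(J-\sin(2k\kappa)\Sigma_1-\cos(2k\kappa)\Sigma_2\big).
\end{equation}
By \eqref{carmona} with $w=e^{i\kappa}$, the measures $|\bw_N(x)|^{-2}dx$ converge as $N\to\infty$ to a positive constant multiple of $\mu(E+\sin\kappa\,\cdot\,)$.

\medskip\noindent\textbf{The circular chain.} Given $\gamma>0$, let $\xi_1,\xi_2,\dots$ be independent and rotationally invariant, with $|\xi_k|^2\sim\mathrm{Beta}(1,k/\gamma^2)$. Let $\mu^\circ$ be the probability measure on the unit circle with these Verblunsky coefficients. Set
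\[
D_k=\tfrac12\Id,\qquad A_k=\frac{\Id-\Re\xi_k\,\Sigma_1-\Im\xi_k\,\Sigma_2}{\sqrt{1-|\xi_k|^2}}.
\]
Then \eqref{chain} is the Szeg\H o recursion for the real and imaginary parts of $e^{-ikx/2}\varphi_k^*(e^{ix})$, where $\varphi_k^*$ is the reversed orthonormal polynomial. By the Bernstein--Szeg\H o approximation \citep{Sim}, $|\bw_N(x)|^{-2}dx$ converges vaguely to $2\pi$ times the periodic lift of $\mu^\circ$.

\begin{theorem}[\cite{CN}]\label{thm:CN}
Let $G$ be the centered Gaussian field on the circle with covariance $-2\log|e^{i\theta}-e^{i\theta'}|$. For $\gamma<1$ let $\M^\circ_\gamma$ be the chaos $e^{\gamma G-\gamma^2\E G^2/2}\frac{d\theta}{2\pi}$, and let $\M_1^\circ=\lim_{\gamma\uparrow1}\M^\circ_\gamma/(1-\gamma)$. If $\gamma\le1$, then $\mu^\circ$ has the law of $\M^\circ_\gamma$ divided by its total mass.
\end{theorem}

\subsection{Dirac systems}

Let $R_t$ be a locally bounded function whose values are real positive semidefinite $2\times2$ matrices. Consider
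\begin{equation}\label{dirac}
\by'=-zJR_t\by .
\end{equation}
A path $x_t+iy_t$ in $\HH$ defines such a function by
\begin{equation}\label{Rpath}
R_t=\frac1{2y_t}\mat1{-x_t}{-x_t}{x_t^2+y_t^2}.
\end{equation}
Equivalently, $R_t=\frac12X_t^\top X_t$ for any $X_t\in\SL$ with $X_t^{-1}i=x_t+iy_t$. In this case \eqref{dirac} is the eigenvalue equation of the Dirac operator of \cite{VV17}.

The form $Q(\by)=\Im(y_1\bar y_2)$ is invariant under $\SL$, and solutions of \eqref{dirac} satisfy
\begin{equation}\label{Qmono}
Q(\by)'=\Im z\cdot\by^*R_t\by .
\end{equation}
Let $R$ be given by \eqref{Rpath} for a continuous path, and let $z\in\HH$. Since $\operatorname{tr}R\ge1$, the system is in the limit point case at infinity \citep{Rem}. That is, up to a scalar there is exactly one nonzero solution with $Q\le0$ on $[1,\infty)$. By \eqref{Qmono} we may normalize it by $\by(1)=(1,m(z))^\top$ with $m(z)\in\HH$. We call $m$ the Weyl function of $R$. For $R=\frac12\Id$ it equals $i$.

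\begin{lemma}\label{lem:cont}
Let $R$ come from a continuous path on $[\delta,\infty)$, where $\delta\le1$. Suppose that the $R^n$ are uniformly bounded and converge weakly to $R$ on every compact interval. Then solutions with convergent initial data converge locally uniformly in $(t,z)$. If $z\in\HH$, $t_n\to\infty$, and the solution for $R^n$ with $\by(1)=(1,m_n)^\top$ has $Q(\by(t_n))\le0$, then $m_n\to m(z)$.
\end{lemma}

\begin{proof}
By Gronwall's inequality the solutions are locally bounded and equicontinuous. Every limit point solves the integral form of \eqref{dirac}, which proves the first claim. For the second, rescale $(1,m_n)$ to unit length. By \eqref{Qmono} any limit point of these vectors starts a solution for $R$ with $Q\le0$ on $[1,\infty)$.
\end{proof}

\section{Coupling construction}\label{s:coupling}

In this section $A_k$ belongs to either of the two chains, and $\gamma>0$ is arbitrary. We write $\cB$ for standard hyperbolic Brownian motion started at $i$. Recall that $\log\Im\cB(s)$ is a standard Brownian motion with drift $-1/2$.

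\subsection{The limit of the walk}

The following diffusion limit is of the type proved in \cite{KVV}.

\begin{lemma}\label{lem:walk}
For $\delta>0$ the process $(T_{\lfloor nt\rfloor,\lfloor n\delta\rfloor})_{t\ge\delta}$ converges in law, locally uniformly, to a continuous process $(T_t)_{t\ge\delta}$. The law of the limit is invariant under conjugation by rotations, and $T_t^{-1}i=\cB(2\gamma^2\log(t/\delta))$. Moreover, $\E\max_{k\le l\le2k}\|T_{l,k}\|^2$ is bounded for large $k$.
\end{lemma}

\begin{proof}
Let $c=\gamma$ for the Schr\"odinger chain and $c=0$ for the circular one. Let $B_0,B_1,B_2$ be independent real Brownian motions evaluated at time $\log(t/\delta)$, and set
\[
Y=cB_0J+\frac\gamma{\sqrt2}(B_1\Sigma_1+B_2\Sigma_2).
\]
For large $k$ we have
\begin{equation}\label{Amom}
\E A_k=a_k\Id,\quad 1\le a_k=1+\frac{\gamma^2-c^2}{2k}+O(k^{-2}),\qquad\E\|A_k-\Id\|^4=O(k^{-2}).
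\end{equation}
In the circular case $A_k-\Id$ differs from $-\Re\xi_k\Sigma_1-\Im\xi_k\Sigma_2$ by $O(1/k)$ in $L^2$, and $\E|\xi_k|^2\sim\gamma^2/k$. In \eqref{Aschr} the sequences $e^{2ik\kappa}$ and $e^{4ik\kappa}$ have bounded partial sums, because $E\ne0$. In both cases the functional central limit theorem gives
\[
\sum_{n\delta<k\le nt}(A_k-\Id)\ \Longrightarrow\ Y_t+\frac{\gamma^2-c^2}2\log(t/\delta)\,\Id .
\]
By \eqref{Amom}, on compact time intervals the martingale parts are bounded in $L^2$ and the drifts have bounded variation. Hence Theorem 5.4 of \cite{KP} applies, and the products converge to the solution of the linear It\^o equation driven by this limit. Since $(dY)^2=(\gamma^2-c^2)\Id\,dt/t$, this is the Stratonovich equation $dT=(\circ\,dY)T$ with $T_\delta=\Id$.

Conjugation by a rotation fixes $J$ and rotates the plane spanned by $\Sigma_1,\Sigma_2$. This gives the invariance. It also shows that $e^{-cB_0J}T$ solves the same equation with $c=0$ and another planar Brownian motion. The factor $e^{-cB_0J}$ does not affect $T^{-1}i$. The matrices $\Sigma_1/2$ and $\Sigma_2/2$ generate unit speed translations along perpendicular geodesics through $i$. So for $c=0$ we have the usual construction of hyperbolic Brownian motion, run for time $2\gamma^2\log(t/\delta)$.

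Finally, \eqref{Amom} shows that $|T_{l,k}v|$ is a submartingale in $l$ for each fixed vector $v$, and that $\E|A_lv|^2\le(1+C/l)|v|^2$. Doob's inequality gives the last claim.
\end{proof}

\subsection{Path coupling}

We view the chain from its position at time $n$. For $t\ge0$ define
\[
X^n_t=T_{\lfloor nt\rfloor,n}O_n^{-1},\qquad R^n_t=(X^n_t)^\top D_{\lfloor nt\rfloor+1}X^n_t.
\]
For $X\in\SL$ we have $X^{-1}J=JX^\top$. Hence if $\by$ solves \eqref{dirac} for $R^n$, the vectors $X^n_{k/n}\by(k/n)$ evolve by the matrices $W_k(z/n)$. In particular, the solution with $\by(0)=e_1$ satisfies
\begin{equation}\label{yw}
X^n_{k/n}\,\by(k/n)=\bw_k(z/n)/r_n .
\end{equation}

\begin{proposition}\label{prop:coupling}
Fix $0<\delta<1$. Let $R$ be given by \eqref{Rpath} for the path $\cB(2\gamma^2\log(t/\delta))$, $t\ge\delta$, moved by the real affine map that sends its position at $t=1$ to $i$. Every subsequence has a further subsequence along which the processes $(X^n_t)_{t\ge\delta}$ can be coupled with $\cB$ so that, almost surely, $R^n$ and $R$ satisfy the assumptions of Lemma \ref{lem:cont}.
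\end{proposition}

\begin{proof}
The direction of $T_{\lfloor n\delta\rfloor,0}e_1$ is independent of the process in Lemma \ref{lem:walk}. Along a subsequence it converges in law to a unit vector $v$ independent of $T$. By Skorokhod's theorem we may take the joint convergence to be almost sure. Then $X^n_t\to X_t=T_tT_1^{-1}O^{-1}$ locally uniformly, where $O$ rotates $T_1v$ to a positive multiple of $e_1$. Since $X$ is continuous and $D_{\lfloor nt\rfloor+1}\to\frac12\Id$ weakly, $R^n\to\frac12X^\top X$ weakly.

Let $O'$ be the rotation with $O'v=e_1$. Rotations fix $i$, so
\[
X_t^{-1}i=(OT_1O'^{-1})\,(O'T_tO'^{-1})^{-1}i .
\]
The first factor is upper triangular, so it acts as a real affine map, and $X_1^{-1}i=i$. The process $O'TO'^{-1}$ has the law of $T$. This identifies the path.
\end{proof}

\section{Perturbation bounds}\label{s:pert}

\subsection{Bounds in terms of the path}

Let $A_k\in\SL$ be any sequence. For $k\le l$ put $c_{l,k}=\|T_{l,k}\|r_k/r_l$, and define
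\[
L_n=\max_{l\le n}\sum_{k=0}^lc_{l,k},\qquad U_n=\sum_{k=0}^n\sup_{l\ge k}c_{l,k},\qquad\Theta_j=\max_{2^j\le k\le l\le2^{j+1}}\|T_{l,k}\|.
\]
Note that $L_n\le U_n$. These two quantities play the role that Hilbert--Schmidt norms have in \cite{VV20}.

\begin{lemma}\label{lem:norm}
If $2^i\le k<2^{i+1}$ and $l\ge k$, then
\[
c_{l,k}\le3r_k^2\sum_{j\ge i,\ 2^j\le l}\Theta_j^3\,r_{2^j}^{-2}.
\]
\end{lemma}

\begin{proof}
With $s_k=-\Re b_k$ we have
\[
O_kT_{k,0}=\mat{r_k}{r_ks_k}0{1/r_k},\qquad O_lT_{l,k}O_k^{-1}=\mat{r_l/r_k}{r_kr_l(s_l-s_k)}0{r_k/r_l}.
\]
Therefore
\[
|s_l-s_k|\le\frac{\|T_{l,k}\|}{r_kr_l}\le r_k^{-2}+r_l^{-2}+|s_l-s_k|.
\]
On the block $[2^j,2^{j+1}]$ we have $r^{-1}\le\Theta_j/r_{2^j}$. By the first inequality, $s$ oscillates by at most $\Theta_j^3r_{2^j}^{-2}$ on this block. Sum over the blocks and use the second inequality.
\end{proof}

\begin{lemma}\label{lem:pert}
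Let $\Xi_k$ be complex matrices with $\|\Xi_k\|\le h$, and let
\[
\bw_l=A_l(\Id+\Xi_l)\cdots A_1(\Id+\Xi_1)e_1 .
\]
\begin{enumerate}
\item[(a)] If $hL_n\le1/3$, then $|\bw_l-T_{l,0}e_1|\le r_l/2$ for all $l\le n$.
\item[(b)] If $\tilde\bw_n$ is obtained by replacing $\Xi_1,\dots,\Xi_p$ with $0$, then $|\bw_n-\tilde\bw_n|\le r_n\,hU_p\,e^{hU_n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\bw_l-T_{l,0}e_1=\sum_{k<l}T_{l,k}\Xi_{k+1}\bw_k$. So $\Delta=\max_{l\le n}|\bw_l-T_{l,0}e_1|/r_l$ satisfies $\Delta\le hL_n(1+\Delta)$, which proves (a).

For (b), expand $\bw_n$ into the terms
\[
T_{n,k_j}\Xi_{k_j+1}T_{k_j,k_{j-1}}\cdots\Xi_{k_1+1}T_{k_1,0}e_1,\qquad0\le k_1<\dots<k_j<n.
\]
The ratios of the $r$'s telescope, so such a term has norm at most $r_n\prod_i(h\sup_{l\ge k_i}c_{l,k_i})$. The difference $\bw_n-\tilde\bw_n$ is the sum of the terms with $k_1<p$.
\end{proof}

\subsection{The singular end}

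\begin{proposition}\label{prop:tight}
For either chain the sequence $U_n/n$ is tight.
\end{proposition}

\begin{proof}
Since $\Theta_j\le\max_{2^j\le l\le2^{j+1}}\|T_{l,2^j}\|^2$, Lemma \ref{lem:walk} shows that $\E\Theta_j$ is bounded for large $j$. For a unit vector $v$ we have $|T_{2k,k}v|^{-1}\le\|T_{2k,k}\|$, which is bounded in $L^2$. The same lemma therefore gives, uniformly in $v$,
\[
\E|T_{2k,k}v|^{-1}\longrightarrow\E\sqrt{\Im\cB(2\gamma^2\log2)}=2^{-\gamma^2/4}<1.
\]
By independence there are $\theta<1$ and $i_0$ with $\E(r_{2^i}/r_{2^j})\le\theta^{j-i}$ and $\E\Theta_j\le C$ for $j\ge i\ge i_0$. This is the form of linear escape that we need.

By Lemma \ref{lem:norm}, for $2^i\le k<2^{i+1}$,
\[
\sup_{l\ge k}c_{l,k}\le c_i^*:=3\sum_{j\ge i}\Theta_i^2\,\Theta_j^3\,(r_{2^i}/r_{2^j})^2 .
\]
Subadditivity of $x^{1/9}$ and H\"older's inequality with three equal exponents give
\[
\E(c_i^*)^{1/9}\le C\sum_{j\ge i}\theta^{2(j-i)/9}\le C',\qquad i\ge i_0.
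\]
Hence $n^{-1}\sum_{i\ge i_0,\,2^i\le n}2^ic_i^*$ has a bounded moment of order $1/9$. The remaining $2^{i_0}$ terms of $U_n$ do not depend on $n$. They are finite because $c_{l,k}\le c_{l,p}c_{p,k}$ for $k\le p\le l$.
\end{proof}

\section{Proof of Theorem \ref{thm:chaos}}\label{s:proof}

We first show that the two chains have the same local limit.

\begin{proposition}\label{prop:univ}
For each $\gamma>0$ there is an almost surely nonzero random Radon measure $\sigma$ on $\R$ with the following property. For either chain with parameter $\gamma$, and any $N=N(n)$ with $N/n\to\infty$,
\[
\sigma_n=\frac{r_n^2\,dx}{\pi|\bw_N(x/n)|^2}\ \longrightarrow\ \sigma\qquad\text{vaguely, in law.}
\]
\end{proposition}

\begin{proof}
\emph{Step 1: splitting at time $n$.} Define
\[
F_n(z)=O_n\bw_n(z/n)/r_n,\qquad\chi(z)=O_n\big(W_N(z/n)\cdots W_{n+1}(z/n)\big)^{-1}\binom1i .
\]
Both are values at $t=1$ of solutions of \eqref{dirac} for $R^n$. The first solution has $Q=0$ at $t=0$, by \eqref{yw}. The second has $Q=-1$ at $t=N/n$. So for $\Im z\ge0$ we have $Q(F_n)\ge0$ and $Q(\chi)\le-1$, with equality for real $z$. In particular $m_n=\chi_2/\chi_1\in\HH$.

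For a nonzero vector $F=(F^1,F^2)^\top$ with $Q(F)\ge0$ and for $m\in\HH$, set
\[
g(F,m)=\frac{F^1+mF^2}{F^2-mF^1}.
\]
The denominator does not vanish, because $Q((1,m)^\top)<0$. We have
\begin{equation}\label{cayley}
\left|\frac{1+ig}{1-ig}\right|=\left|\frac{F^2+iF^1}{F^2-iF^1}\right|\left|\frac{1+im}{1-im}\right|\le\left|\frac{1+im}{1-im}\right|<1.
\end{equation}
Thus $g_n=g(F_n,m_n)$ maps $\HH$ to $\HH$ and extends analytically across $\R$. On $\R$ we have $\Im m_n=|\chi_1|^{-2}$, and so
\[
\Im g_n(x)=\frac{|F_n|^2\,\Im m_n}{|F_n^2-m_nF_n^1|^2}=\frac{|F_n|^2}{|\det(F_n,\chi)|^2}=\frac{|F_n(x)|^2\,r_n^2}{|\bw_N(x/n)|^2}.
\]
Hence $\sigma_n=|F_n|^{-2}\varrho_n$, where $\varrho_n$ is the measure in the Herglotz representation of $g_n$.

\emph{Step 2: convergence of $(F_n,m_n)$.} We work in the Polish space of pairs consisting of an entire vector valued function and an analytic function on $\HH$, with locally uniform convergence. Let $F_{n,\delta}$ be the value at $t=1$ of the solution for $R^n$ started from $e_1$ at time $\lfloor n\delta\rfloor/n$. By Proposition \ref{prop:coupling}, Lemma \ref{lem:cont} and Montel's theorem, the law of $(F_{n,\delta},m_n)$ converges to a law $\mathcal L_\delta$ that depends only on $\gamma$ and $\delta$. Under $\mathcal L_\delta$ the second coordinate is the Weyl function of $R$, and its law does not depend on $\delta$.

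Passing from $F_n$ to $F_{n,\delta}$ amounts to deleting the factors $e^{-zJD_k/n}$ with $k\le n\delta$. Lemma \ref{lem:pert}(b) gives, for $|z|\le M\le n$,
\[
|F_n(z)-F_{n,\delta}(z)|\le\frac{MU_{\lfloor n\delta\rfloor}}n\,e^{MU_n/n}.
\]
By Proposition \ref{prop:tight} this tends to $0$ in probability as $n\to\infty$ and then $\delta\to0$. Therefore $\mathcal L_\delta$ is Cauchy in the Prokhorov metric as $\delta\to0$, and $(F_n,m_n)$ converges in law to a pair $(F,m)$ with law $\lim_\delta\mathcal L_\delta$. This law is the same for both chains.

\emph{Step 3: $F$ has no zeros.} Let $p=\lfloor n\delta\rfloor$ and $\Theta=\max_{p\le k\le l\le n}\|T_{l,k}\|$. For fixed $\delta$ these maxima are tight, by Lemma \ref{lem:walk}. Expanding the product shows that $\|W_n(z/n)\cdots W_{p+1}(z/n)\|\le\Theta e^{M\Theta}$ for $|z|\le M$. Also $r_n\le\Theta r_p$. On the event $MU_p/n\le1/3$, Lemma \ref{lem:pert}(a) gives $|\bw_p(z/n)|\ge r_p/2$, and so
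\[
\min_{|z|\le M}|F_n(z)|\ge\big(2\Theta^2e^{M\Theta}\big)^{-1}.
\]
This event has probability close to $1$ for small $\delta$ and large $n$. Hence $F$ almost surely has no zeros.

Realize the convergence of Step 2 almost surely. Then $g_n\to g=g(F,m)$ locally uniformly on $\HH$, so $\varrho_n$ converges vaguely to the Herglotz measure $\varrho$ of $g$. It follows that $\sigma_n\to\sigma:=|F|^{-2}\varrho$.

\emph{Step 4: $\sigma\ne0$.} If $\varrho=0$, then $g(z)=a+bz$ with $a,b$ real. The left side of \eqref{cayley} then tends to $1$ along $z=iy$ as $y\to\infty$. On the other hand, $m(iy)$ is the value at $i$ of the Weyl function of $t\mapsto R_{1+(t-1)/y}$. As $y\to\infty$ this matrix function converges locally uniformly to $R_1=\frac12\Id$. Lemma \ref{lem:cont} gives $m(iy)\to i$, which contradicts \eqref{cayley}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
For fixed $n$, the measure $\sigma_n$ has an almost sure vague limit $\tilde\sigma_n$ as $N\to\infty$. Choosing $N(n)$ large enough in Proposition \ref{prop:univ}, we see that $\tilde\sigma_n\to\sigma$ in law for both chains. For the Schr\"odinger chain $\tilde\sigma_n$ is a positive multiple of $\mu(E+\frac{\sin\kappa}n\,\cdot\,)$. For the circular chain it is a positive multiple of the lift of $\mu^\circ$, dilated by $n$.

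We identify $\sigma$ using the circular chain. In the coordinate $\theta=2\arctan(x/2n)$ the field $G$ has covariance
\[
-2\log|x-y|+a(x)+a(y),\qquad a(x)=\log n+\log\Big(1+\frac{x^2}{4n^2}\Big).
\]
So $G-\bar G$ has the law of $\mathsf h$, where $\bar G$ is the average of $G$ over $x\in[-1,1]$. Subcritical chaos does not depend on the regularization \citep{Sha}. Regularizing in $x$, we find that in this coordinate
\[
\M^\circ_\gamma=C_{n,\gamma}\,e^{\gamma\bar G}\Big(1+\frac{x^2}{4n^2}\Big)^{-1-\gamma^2}\M_\gamma .
\]
The constant $C_{n,\gamma}$ is positive and continuous in $\gamma\in(0,1]$. Dividing by $1-\gamma$ and passing to the limit extends the identity to $\gamma=1$.

The map $x\mapsto2n\arctan(x/2n)$ tends to the identity locally uniformly. By Theorem \ref{thm:CN}, $\tilde\sigma_n/\tilde\sigma_n([-1,1])$ therefore converges in law to $\hat\M=\M_\gamma/\M_\gamma([-1,1])$. The masses $\tilde\sigma_n([-1,1])$ are tight. Along a subsequence we conclude that $\sigma$ has the law of $\Upsilon\hat\M$, for some $\Upsilon\ge0$ defined jointly with $\hat\M$. Since $\sigma\ne0$, we have $\Upsilon>0$.

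Thus $\sigma$ has no atoms, it charges $[-1,1]$, and its normalization has the law of $\hat\M$. Now apply the continuous mapping theorem to the Schr\"odinger chain with $n=\lfloor\sin\kappa/\eps\rfloor$. The rounding introduces a dilation by $1+o(1)$, which does not change the limit.
\end{proof}

\section{Energies with an atypical rate of escape}\label{s:dim}

From now on $A_k=A_k(x)$ is the matrix in \eqref{transfer}. Thus $r_k=|\bu_k|$, $\Theta_j$ and $L_n$ are functions of the energy $x$. Since $\|A_k(x)^{-1}A_k(y)-\Id\|=|x-y|$, Lemma \ref{lem:pert} applies with $h=|x-y|$.

Fix a compact interval $I\subset(-2,2)\setminus\{0\}$. Constants may depend on $I$. As $I$ is arbitrary, each estimate also holds on a slightly larger interval $I^+$. For $x=2\cos\kappa$ put
\[
\rho_n(x)=|u_{n+1}(x)-e^{-i\kappa}u_n(x)|^2,\qquad\phi_x(q)=\gamma(x)^2q(q-1).
\]
The ratio $\rho_n/r_n^2$ is bounded above and below on $I$. Let $\FF_n=\sigma(\omega_1,\dots,\omega_n)$. The next two lemmas are proved in the Appendix.

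\begin{lemma}\label{lem:unif}
Almost surely there is a finite $C$ such that for all $x\in I$, $j\ge0$, $n\ge2$ and $t\in\R$,
\[
\log\Theta_j(x)\le C\sqrt{j+1},\qquad\Big|\#\big(\cN_{n,t}\cap(x,\infty)\big)-\frac n\pi\arccos\frac x2\Big|\le C\log n.
\]
\end{lemma}

\begin{lemma}\label{lem:mom}
Let $1\le k\le n$ and $x,y\in I$, and let $q,q'$ range over a bounded set. Then
\[
\E\Big[\Big(\frac{\rho_k(x)}{\rho_n(x)}\Big)^q\,\Big|\,\FF_k\Big]=\Big(\frac nk\Big)^{\phi_x(q)}e^{O(k^{-1/2})}.
\]
If $d=|x-y|\ge1/k$, then
\[
\E\Big[\Big(\frac{\rho_k(x)}{\rho_n(x)}\Big)^q\Big(\frac{\rho_k(y)}{\rho_n(y)}\Big)^{q'}\,\Big|\,\FF_k\Big]=\Big(\frac nk\Big)^{\phi_x(q)+\phi_y(q')}e^{O(k^{-1/2}+(kd)^{-1})}.
\]
The implied constants are deterministic and uniform.
\end{lemma}

The parabola $f_x$ is dual to $\phi_x$. For $q=q_x(\alpha):=(1+\gamma(x)^2-\alpha)/(2\gamma(x)^2)$ we have
\begin{equation}\label{legendre}
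\phi_x'(q)=1-\alpha,\qquad\phi_x(q)+q(\alpha-1)=f_x(\alpha)-1.
\end{equation}

\subsection{From the walk to the measure}

We work on the event of Lemma \ref{lem:unif}. We write $a\lesssim b$ if $a\le n^{o(1)}b$ as $n\to\infty$, uniformly in the energy. Starred sums run over powers of two. Define
\[
S_n=\sum_{k=0}^nr_k^2=K_n+K_{n+1},\qquad\Lambda_n=\max_{l\le n}S_l/r_l^2 .
\]
The recursion gives $K_n\le S_n\le CK_n$. On each dyadic block below $2n$, $r_k$ varies by a factor $n^{o(1)}$. Hence
\begin{equation}\label{Sn}
n\rho_n\lesssim S_n\lesssim\dsum_{k\le n}k\rho_k,
\end{equation}
and $S_{2k}\lesssim S_k$ for $k\le n$. Next we claim that
\begin{equation}\label{Ln}
\Lambda_n\le L_n\lesssim\dsum_{k\le n}\frac{K_k}{r_k^2}\lesssim\Lambda_n .
\end{equation}
The first inequality follows from $\|T_{l,k}\|\ge r_k/r_l$, and the last one is clear. For the middle one, sum Lemma \ref{lem:norm} over $k$ and use $c_{l,0}\le Cc_{l,1}$. This gives $L_n\le C\sum_{2^j\le n}\Theta_j^3S_{2^{j+1}}/r_{2^j}^2$.

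By Lemma \ref{lem:unif} there is a random $C_1$ with the following property. For large $n$ and all $t$, every open subinterval of $I^+$ of length
\[
\eps_n=C_1\frac{\log n}n
\]
contains at least one and at most $O(\log n)$ points of $\cN_{n,t}$.

\begin{proposition}\label{prop:mass}
For all large $n$ and all $x\in I$,
\begin{equation}\label{twosided}
\mu_{1/(3L_n(x))}(x)\le\frac8{S_n(x)},\qquad\mu_{\eps_n}(x)\ge\frac1{S_n(x)}.
\end{equation}
In particular, if $\alpha>0$ and $\rho_n(x)=n^{\alpha-1+o(1)}$, then $x\in\cE_\alpha$.
\end{proposition}

\begin{proof}
Let $P(y)=\sum_{k=0}^n\langle\bu_k(x),\bu_k(y)\rangle$. Orthonormality gives $\int P^2d\mu\le2S_n(x)$. Lemma \ref{lem:pert}(a) gives $P(y)\ge S_n(x)/2$ for $|y-x|\le1/(3L_n(x))$. The first bound follows.

If $u_n(x)\ne0$, then $x$ is a point $y_j$ of $\cN_{n,t}$ for some $t$. By \eqref{CMS},
\[
1/K_n(x)\le\mu((y_{j-1},y_{j+1}))\le\mu_{\eps_n}(x).
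\]
This extends to the zeros of $u_n$ because $\mu_{\eps_n}$ is upper semicontinuous.

Under the last assumption $S_n(x)=n^{\alpha+o(1)}$, and $L_n(x)=n^{1+o(1)}$ by \eqref{Ln}. Now use \eqref{twosided}.
\end{proof}

For a converse we have to exclude the energies at which $\Lambda_n$ stays much larger than $n$.

\begin{lemma}\label{lem:slow}
Let $0<\delta<1$ and $p_i=\lceil\exp((1+\delta)^i)\rceil$. The set $\cX_\delta$ of $x\in I$ such that $\Lambda_{p_i}(x)>p_i^{1+\delta}$ for all large $i$ has dimension zero.
\end{lemma}

\begin{proof}
Let $I'\subset I^+$ be an interval of length at most $3/n$. By \eqref{average} with $w=i$ and Lemma \ref{lem:unif}, $\int_{I'}K_k/r_k^2\,dx=O(\log n)$ for $k\le n$. So \eqref{Ln} gives
\begin{equation}\label{intL}
\int_{I'}L_n\,dx\lesssim1 .
\end{equation}

Suppose that $\Lambda_n(x)>n^{1+\delta}$ and $|y-x|\le n^{-1-\delta}$. Then $L_n(y)>n^{1+\delta}/9$. Indeed, otherwise Lemma \ref{lem:pert}(a) at $y$ would give $r_k(x)/r_k(y)\in[\frac12,\frac32]$ for $k\le n$, and hence $\Lambda_n(x)\le9\Lambda_n(y)\le9L_n(y)\le n^{1+\delta}$.

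Each such $x$ is thus the center of an interval of length $2n^{-1-\delta}$ on which $L_n$ has integral at least $2/9$. By \eqref{intL}, the part of $\{\Lambda_n>n^{1+\delta}\}$ inside any interval of length $1/n$ is covered by $n^{o(1)}$ intervals of length $n^{-1-\delta}$. Apply this successively with $n=p_{i_0},\dots,p_i$. The set on which the inequality holds for all indices from $i_0$ on is covered by $C\prod_{j\le i}p_j^{o(1)}=p_{i+1}^{o(1)}$ intervals of length $1/p_{i+1}$. So it has dimension zero, and $\cX_\delta$ is a countable union of such sets.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop:upper}
Almost surely, $\dim(\cE_\alpha\cap I)\le\max_{x\in I}\max(f_x(\alpha),0)$ for all $\alpha>0$.
\end{proposition}

\begin{proof}
Let $\cA\subset(0,\infty)$ be a compact interval and $\bar f=\max_{I\times\cA}f$. For $y\in I$ let $a$ be the point of $\cA$ closest to $1+\gamma(y)^2$. Apply Markov's inequality to $\rho_n(y)^{-q_y(a)}$. By Lemma \ref{lem:mom} and \eqref{legendre},
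\[
\PP\Big(1+\frac{\log\rho_n(y)}{\log n}\in\cA\Big)\le Cn^{\bar f-1}.
\]
Let $\mathcal G_n$ be the set of $y\in I\cap n^{-1-2\delta}\ZZ$ for which this event occurs. By the Borel--Cantelli lemma, almost surely $\#\mathcal G_n\le n^{\bar f+3\delta}$ for all large $n$ in the sequence $(p_i)$. The points lying within $n^{-1-2\delta}$ of $\mathcal G_n$ for infinitely many such $n$ therefore form a set of dimension at most $\max(\bar f+3\delta,0)$. We may assume this for all rational $\delta$ and all $\cA$ with rational endpoints.

Let $\alpha$ be in the interior of $\cA$ and $x\in(\cE_\alpha\cap I)\setminus\cX_\delta$. For infinitely many $n=p_i$ we have $\Lambda_n(x)\le n^{1+\delta}$, and so $L_n(x)\lesssim n^{1+\delta}$. For these $n$, \eqref{twosided} and \eqref{Sn} give
\[
n^{\alpha-o(1)}\le S_n(x)\le n^{\alpha(1+\delta)+o(1)},\qquad n^{-1-\delta}S_n(x)\le r_n(x)^2\lesssim n^{-1}S_n(x).
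\]
By Lemma \ref{lem:pert}(a), $r_n$ changes by a bounded factor between $x$ and the nearest point of $I\cap n^{-1-2\delta}\ZZ$. If $\delta$ is small in terms of $\alpha$ and $\cA$, this point belongs to $\mathcal G_n$ for infinitely many of these $n$.

Together with Lemma \ref{lem:slow} this gives $\dim(\cE_\alpha\cap I)\le\max(\bar f+3\delta,0)$. Let $\delta\to0$, and then shrink $\cA$ to $\alpha$.
\end{proof}

\subsection{The lower bound}

We use a truncated second moment argument, in the spirit of the study of thick points by \cite{HMP}. It is arranged so that all exponents are treated together.

\begin{proposition}\label{prop:lower}
Let $\cA\subset(0,\infty)$ be a compact interval and $0<s<\min_{I\times\cA}f$. Almost surely, $\dim(\cE_\alpha\cap I)\ge s$ for every $\alpha\in\cA$.
\end{proposition}

\begin{proof}
Let $n_i=\lceil\exp(i^{3/2})\rceil$ and $\ell_i=\log(n_{i+1}/n_i)$, so that $\ell_i$ is of order $i^{1/2}$. Partition $\cA$ into $2^{\lfloor\log_2i\rfloor}$ equal cells, and let $\alpha_i$ be the left endpoint of the cell containing $\alpha$. Then $\alpha_i\to\alpha$. The partitions are nested, so $(\alpha_1,\dots,\alpha_i)$ takes at most $i$ values as $\alpha$ varies.

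With $q=q_x(\alpha_i)$ and $Y_i=\log(\rho_{n_{i+1}}(x)/\rho_{n_i}(x))$, set
\[
\tilde\Gamma_i(x)=e^{-qY_i-\phi_x(q)\ell_i}\,\ind\big(|Y_i-(\alpha_i-1)\ell_i|\le\ell_i^{3/4}\big).
\]
Without the indicator, the conditional mean given $\FF_{n_i}$ is $1+O(n_i^{-1/2})$. To bound the part removed by the indicator, use Lemma \ref{lem:mom} with the exponents $q\pm\theta$, where $\theta=\ell_i^{-1/4}/(2\gamma^2)$. By \eqref{legendre} this part has conditional mean at most
\[
C\exp(\gamma^2\theta^2\ell_i-\theta\ell_i^{3/4})=C\exp\big(-\ell_i^{1/2}/(4\gamma^2)\big).
\]
Thus $\E[\tilde\Gamma_i|\FF_{n_i}]=1+O(\eta_i)$, where $\eta_i=\exp(-ci^{1/4})$ for some $c>0$. For large $i_0$ and $i\ge i_0$ define
\[
\Gamma_i=\frac{\tilde\Gamma_i}{\E[\tilde\Gamma_i|\FF_{n_i}]},\qquad M_i(x)=\prod_{j=i_0}^{i-1}\Gamma_j(x).
\]
For each $x$ this is a martingale of mean one. The constants below do not depend on $i_0$ or $\alpha$.

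Fix $b$ with $\max_{I\times\cA}(1-f)<b<1-s$. By \eqref{legendre}, $\Gamma_j(x)\le\exp((1-f_x(\alpha_j)+o(1))\ell_j)$ deterministically. Since $\log n_i/\log n_{i-1}\to1$, for large $i_0$ we get
\begin{equation}\label{Msup}
M_i(x)\le n_{i-1}^{\,b}.
\end{equation}
Let $d=|x-y|>0$. If $n_jd\ge1$, then dropping the indicators and using Lemma \ref{lem:mom} gives
\begin{equation}\label{decor}
\E[\Gamma_j(x)\Gamma_j(y)|\FF_{n_j}]\le1+C\eta_j+C/(n_jd).
\end{equation}
Let $j_*$ be the first $j\ge i_0$ with $n_jd\ge1$. The product of the right sides of \eqref{decor} over $j\ge j_*$ is bounded. Moreover, either $j_*=i_0$ and $M_{j_*}=1$, or $n_{j_*-1}<1/d$. Bounding one factor by \eqref{Msup}, we obtain for all $i\ge i_0$
\begin{equation}\label{twopoint}
\E M_i(x)M_i(y)\le C\,\E M_{i\wedge j_*}(x)M_{i\wedge j_*}(y)\le Cd^{-b}.
\end{equation}

The kernel $|x-y|^{-s}$ is positive definite, so
\[
\|\varphi\|_s^2=\int_I\int_I\varphi(x)\varphi(y)\big(1+|x-y|^{-s}\big)\,dx\,dy
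\]
defines a norm on bounded functions, and $|\int_I\varphi|\le\|\varphi\|_s$. We have
\[
\E\|M_{i+1}-M_i\|_s^2=\int_I\int_I\E\Big[M_i(x)M_i(y)\big(\E[\Gamma_i(x)\Gamma_i(y)|\FF_{n_i}]-1\big)\Big](1+d^{-s})\,dx\,dy.
\]
For $d\ge n_i^{-1/2}$ use \eqref{decor} and \eqref{twopoint}. For smaller $d$, drop the $-1$ and use \eqref{twopoint} at $i+1$. Since $b+s<1$, the result is at most $C\eta_i$. The increment $M_{i+1}-M_i$ is one of at most $i$ functions as $\alpha$ varies, and hence
\[
\E\sum_{i\ge i_0}\max_{\alpha\in\cA}\|M_{i+1}-M_i\|_s\le C\sum_{i\ge i_0}\sqrt{i\eta_i}\ \longrightarrow\ 0\qquad(i_0\to\infty).
\]

So almost surely there is an $i_0$ for which the sum on the left is at most $|I|/2$. Then for every $\alpha$ the measures $M_i\,dx$ on $I$ have mass at least $|I|/2$ and bounded norm. Any weak limit point is a nonzero measure of finite $s$-energy. It is supported on the closed set
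\[
\big\{x\in I:\ |Y_i-(\alpha_i-1)\ell_i|\le\ell_i^{3/4}\text{ for all }i\ge i_0\big\},
\]
which therefore has dimension at least $s$.

On this set $\log\rho_{n_i}=(\alpha-1+o(1))\log n_i$. Between $n_i$ and $n_{i+1}$ there are $O(i^{1/2})$ dyadic blocks, each with $\log\Theta_j=O(i^{3/4})$. So $\log\rho_n$ varies there by $O(i^{5/4})=o(\log n_i)$. By Proposition \ref{prop:mass} the set is contained in $\cE_\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
Apply Propositions \ref{prop:upper} and \ref{prop:lower} for all rational $s$ and all $I,\cA$ with rational endpoints. The upper bound follows because $\cU\setminus\{0\}$ is a countable union of such intervals $I$. If $f_x(\alpha)>s>0$ for some $x\in\cU$, then by continuity there are such intervals $I\subset\cU\setminus\{0\}$ and $\cA\ni\alpha$ with $\min_{I\times\cA}f>s$. This gives the lower bound.
\end{proof}

\section{Moment sums and the return probability}\label{s:Lq}

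\begin{proof}[Proof of Theorem \ref{thm:Lq}]
\emph{Upper bound on $Z_q$.} Given a small $\eps$, let $n\ge4$ be the smallest power of two with $\eps_n\le\eps/2$. Then $n\eps$ is of order $\log n$.

Let $q\le0$. By \eqref{twosided}, $\mu_\eps(x)\ge1/S_n(y)$ whenever $|y-x|\le\eps/2$. So $Z_q(I,\eps)\le\eps^{-1}\int_{I^+}S_n^{-q}dy$.

Let $q>0$. By \eqref{CMS}, for every $t$ the mass $\mu_\eps(x)$ is at most the sum of $1/K_n(y)$ over the $O(\log n)$ points $y\in\cN_{n,t}$ with $|y-x|\le2\eps$. Hence $Z_q(I,\eps)\lesssim\sum_{y\in\cN_{n,t}\cap I^+}K_n(y)^{-q}$, uniformly in $t$. Averaging by \eqref{average} gives $Z_q(I,\eps)\lesssim\int_{I^+}K_n^{1-q}r_n^{-2}dy$.

By \eqref{Sn}, in all cases $Z_q(I,\eps)\lesssim\int_{I^+}\Psi_n\,dy$, where
\[
\Psi_n=\begin{cases}
\displaystyle n\dsum_{k\le n}(k\rho_k)^{-q},&q\le0,\\[12pt]
\displaystyle\rho_n^{-1}\dsum_{k\le n}(k\rho_k)^{1-q},&0<q<1,\\[12pt]
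n^{1-q}\rho_n^{-q},&q\ge1.
\end{cases}
\]
Put $\tau_0(y,q)=(q-1)(1-\gamma(y)^2q)$. Lemma \ref{lem:mom} gives $\E\Psi_n(y)\le Cn^{-\tau_0}\log n$ for $q\notin(0,1)$. For $0<q<1$, condition on $\FF_k$ and use $\phi_y(1)=0$ to get
\[
\E\Psi_n(y)\le C\dsum_{k\le n}k^{-\tau_0}\le Cn^{-\min(\tau_0,0)}\log n .
\]
Apply the Borel--Cantelli lemma along powers of two and shrink $I^+$ to $I$. Almost surely,
\begin{equation}\label{first}
\liminf_{\eps\to0}\frac{\log Z_q(I,\eps)}{\log\eps}\ge\begin{cases}\min_{y\in I}\tau_0(y,q),&q\notin(0,1),\\ \min_{y\in I}\min(\tau_0(y,q),0),&q\in(0,1).\end{cases}
\end{equation}
Since $Z_q(I,\eps)$ is monotone in $q$ and in $I$, this holds for all $q$ and $I$ simultaneously.

Fix $q$ and $x\in I$, write $\gamma=\gamma(x)$, and apply \eqref{first} to small intervals around $x$. If $-1/\gamma\le q\le q_\gamma$, or if $\gamma\ge1$ and $q_\gamma\le q<1$, the right side tends to $\tau(\gamma,q)$ as the interval shrinks. If $\gamma\ge1$ and $q\ge1$, then $\tau(\gamma,q)=0$ and we use $Z_q\le3$. In the remaining cases let $p=\pm1/\gamma$ have the sign of $q$. Then $Z_q\le Z_p^{q/p}$ and $\tau(\gamma,q)=\frac qp\tau(\gamma,p)$, so we are back in the first case. Covering $I$ by finitely many small intervals shows that the liminf is at least $\min_{x\in I}\tau(\gamma(x),q)$.

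\emph{Lower bound on $Z_q$.} Let $x$ be an interior point of $I$, and let $(1-\gamma)^2<\alpha<(1+\gamma)^2$ with $\gamma=\gamma(x)$. Then $f_x(\alpha)>0$. Fix a small $\eta>0$. By Theorem \ref{thm:dim} there are $\eps_0>0$ and a set $\cE'\subset I$, at positive distance from the endpoints, such that $\dim\cE'>f_x(\alpha)-\eta$ and
\[
\eps^{\alpha+\eta}\le\mu_\eps(y)\le\eps^{\alpha-\eta}\qquad\text{for }y\in\cE',\ \eps\le\eps_0.
\]
Lower box dimension dominates Hausdorff dimension. So for all small $\eps$, at least $\eps^{-f_x(\alpha)+\eta}$ points $x'\in I\cap\eps\ZZ$ lie within $\eps/2$ of some $y\in\cE'$. For these points $\mu_{\eps/2}(y)\le\mu_\eps(x')\le\mu_{2\eps}(y)$. Letting $\eta\to0$, we get
\[
\limsup_{\eps\to0}\frac{\log Z_q(I,\eps)}{\log\eps}\le q\alpha-f_x(\alpha).
\]
The infimum of the right side over $\alpha$ is $\tau(\gamma,q)$, unless $\gamma>1$ and $q>\gamma^{-2}$.

In that last case we need $Z_q\ge\eps^{o(1)}$. Choose an interval $I'\subset I$ around $x$ and $p<1$ with $p>\gamma(y)^{-2}$ on $I'$. By \eqref{twosided} the measure $\mu$ charges every subinterval of $I'$, so $Z_1(I',\eps)$ is bounded below. If $q\le1$, then $Z_q\ge Z_1$ and we are done. If $q>1$, H\"older's inequality gives $Z_1\le Z_p^\theta Z_q^{1-\theta}$ for some $\theta\in(0,1)$. Since $Z_p(I',\eps)\le\eps^{-o(1)}$ by \eqref{first}, the claim follows. Finally, $\tau$ is continuous, so the interior points $x$ suffice.
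\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:return}]
Let $\nu$ be the restriction of $\mu$ to $I$. The indicator of $[-1,1]$ lies between $(1-|s|)_+$ and $8\sin^2(s/2)/s^2$. Taking Fourier transforms shows that $\frac1t\int_0^t|\hat\nu(s)|^2ds$ is comparable to $(\nu\times\nu)\{|x-y|\le1/t\}$. For large $t$ this lies between $\frac13Z_2(I^-,\frac1{2t})$ and $Z_2(I^+,\frac1t)$, where $I^-$ and $I^+$ are slightly smaller and larger intervals. The corollary follows from Theorem \ref{thm:Lq}, since $\tau(\gamma,2)$ is continuous and nonincreasing in $\gamma$.
\end{proof}

\section{Appendix}

We prove Lemmas \ref{lem:unif} and \ref{lem:mom} with the modified Pr\"ufer variables used in \cite{KLS}. Let $x=2\cos\kappa\in I$, let $u$ be a nonzero real solution of the eigenvalue recursion, and put $\psi_k=u_{k+1}-e^{-i\kappa}u_k$. Then $\psi_k=e^{i\kappa}\psi_{k-1}-V_ku_k$ and
\begin{equation}\label{impart}
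\Im\psi_k=\Im(e^{i\kappa}\psi_{k-1})=u_k\sin\kappa .
\end{equation}
Set $v_k=\gamma(x)\omega_k/\sqrt k$ and $\zeta_k=e^{-2i\kappa}\bar\psi_{k-1}/\psi_{k-1}$. With the principal logarithm,
\begin{equation}\label{prufer}
\psi_k=e^{i\kappa+\Delta_k}\psi_{k-1},\quad\zeta_{k+1}=e^{-2i\kappa-2i\Im\Delta_k}\zeta_k,\quad\Delta_k=\log\big(1+iv_k(1-\zeta_k)\big).
\end{equation}
By \eqref{impart} the argument of the logarithm is never a negative real number. Its modulus is bounded above and below. If the initial data are deterministic and given at a time before $k$, then $\zeta_k$ is $\FF_{k-1}$-measurable, and
\begin{equation}\label{incr}
|\Delta_k|\le Ck^{-1/2},\qquad|\E[\Delta_k|\FF_{k-1}]|\le C/k .
\end{equation}

\subsection{Uniform estimates}

\begin{proof}[Proof of Lemma \ref{lem:unif}]
Apply \eqref{incr} and the maximal form of Azuma's inequality to the two solutions started from $e_1$ and $e_2$ at time $2^j$. This gives $\PP(\log\Theta_j(x)>C+y)\le4e^{-cy^2}$. By the Borel--Cantelli lemma, the first bound holds on a grid of mesh $4^{-j}$. Expanding the product shows that
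\[
\Theta_j(x+h)\le\Theta_j(x)\exp\big(2^j|h|\Theta_j(x)\big),
\]
which extends the bound to all of $I$.

For the second bound take $u_0=0$, $u_1=1$, and let $\theta_k=k\kappa+\sum_{j\le k}\Im\Delta_j$. This is an argument of $\psi_k$. By \eqref{impart}, $\lfloor\theta_k/\pi\rfloor=\lfloor(\theta_{k-1}+\kappa)/\pi\rfloor$. So $\theta_n/\pi$ is within $O(1)$ of the number of sign changes of $u_1(x),\dots,u_n(x)$. By Sturm's theorem and interlacing, this number is within $O(1)$ of $\#(\cN_{n,t}\cap(x,\infty))$ for every $t$.

By \eqref{incr} and Azuma's inequality, $\PP(|\theta_n-n\kappa|>C\log n)\le n^{-3}$ if $C$ is large. The Borel--Cantelli lemma gives the claim on a grid of mesh $1/n$. Monotonicity of the counting function gives it everywhere.
\end{proof}

\subsection{Exponential moments}

\begin{proof}[Proof of Lemma \ref{lem:mom}]
We prove the second statement. The first follows from the same argument with $q'=0$ and $d$ replaced by $1$. Primes refer to the energy $y$, and $\E_j$ denotes conditional expectation given $\FF_{j-1}$.

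Let $X_j=-2q\Re\Delta_j-2q'\Re\Delta_j'$. We have to estimate the conditional mean of $\exp\sum_{k<j\le n}X_j$. By \eqref{prufer},
\[
2\Re\Delta_j=2v_j\Im\zeta_j+v_j^2\,\Re\big((1-\zeta_j)^2\big)+O(j^{-3/2}).
\]
Hence $j\,\E_j(X_j+\frac12X_j^2)$ equals, up to $O(j^{-1/2})$,
\[
-q\gamma^2\Re\big((1-\zeta_j)^2\big)-q'\gamma'^2\Re\big((1-\zeta_j')^2\big)+2\big(q\gamma\Im\zeta_j+q'\gamma'\Im\zeta_j'\big)^2=\phi_x(q)+\phi_y(q')+P_j .
\]
Here $P_j=\Re\sum_\chi a_\chi\chi_j$, the coefficients $a_\chi$ are bounded and deterministic, and $\chi$ runs over the monomials
\[
\zeta,\quad\zeta^2,\quad\zeta',\quad\zeta'^2,\quad\zeta\zeta',\quad\zeta\bar\zeta' .
\]

By \eqref{prufer} and \eqref{incr}, each monomial satisfies $\chi_{j+1}=e^{i\vartheta_\chi}\chi_j(1+\epsilon_j)$, with $|\epsilon_j|\le Cj^{-1/2}$ and $|\E_j\epsilon_j|\le C/j$. The angles $\kappa,\kappa'$ lie in a compact subinterval of $(0,\pi/2)$ or of $(\pi/2,\pi)$. So $|1-e^{i\vartheta_\chi}|\ge c$ for the first five monomials, and $|1-e^{i\vartheta_\chi}|\ge cd$ for the last one. Define the $\FF_j$-measurable corrector
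\[
G_j=\frac1{j+1}\Re\sum_\chi\frac{a_\chi\chi_{j+1}}{1-e^{i\vartheta_\chi}},\qquad|G_j|\le\frac C{jd}.
\]
Then $G_j-G_{j-1}=-P_j/j+\tilde\epsilon_j$, with $|\tilde\epsilon_j|\le Cj^{-3/2}/d$ and $|\E_j\tilde\epsilon_j|\le Cj^{-2}/d$.

For $j>k$ we have $jd\ge1$, so $X_j+\tilde\epsilon_j=O(j^{-1/2})$. A Taylor expansion gives
\[
\log\E_je^{X_j+G_j-G_{j-1}}=\frac{\phi_x(q)+\phi_y(q')}j+O\big(j^{-3/2}+j^{-2}/d\big).
\]
The error bound is deterministic, so we may iterate from $j=n$ down to $j=k+1$. The errors add up to $O(k^{-1/2}+(kd)^{-1})$. The boundary terms $G_k$ and $G_n$ obey the same bound, and the lemma follows.
\end{proof}

\end{document}
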